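# Rigidity of $L^p$ convolution algebras without isometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gardella and Thiel proved that, for $p\ne2$, a locally compact group is determined by the isometric isomorphism class of its algebra of $p$-pseudofunctions, $p$-pseudomeasures or $p$-convolvers. We show that for every ICC group no norm assumption is needed: the abstract complex algebra determines the group, and determines $p$ up to conjugation. For an arbitrary discrete group, the abstract pseudofunction algebra determines the largest ICC quotient. For arbitrary locally compact groups, we replace isometry by a distortion bound of optimal order in $p$.

## 1. Introduction

Let $G$ be a locally compact group, let $1\le p<\infty$, and let $\lambda$ be the left regular representation on $L^p(G)$. The algebra $PF_p(G)$ is the norm closure of $\lambda(L^1(G))$, the algebra $PM_p(G)$ is its weak\* closure, and $CV_p(G)$ is the commutant of the right translations. For $p=1$ we take $PF_1(G)=L^1(G)$ and $PM_1(G)=CV_1(G)=M(G)=C_0(G)^*$.

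Throughout, $X$ denotes one of $PF$, $PM$, $CV$, and
$$\delta(p)=\left|\tfrac1p-\tfrac12\right|.$$
Thus $\delta(p)=\delta(q)$ means that $p$ and $q$ are equal or conjugate.

### Previous results

Gardella and Thiel [GT], extending the theorems of Wendel and Johnson for $p=1$, proved the following for nontrivial groups. If $p,q$ are not both $2$ and $X_p(G)$ is **isometrically** isomorphic to $X_q(H)$, then $G\cong H$ and $\delta(p)=\delta(q)$.

Later work extends this rigidity to groupoids, embeddings and crossed products [CGT, GG, GR], still for isometric or contractive maps. For $p=q=1$, Kalton and Wood [KW] proved that an isomorphism $L^1(G)\to L^1(H)$ of norm less than $1.246$ forces $G\cong H$. I know of no earlier result that recovers general groups from non-isometric isomorphisms of these algebras when $p>1$, or that recovers all ICC groups without a norm bound, even when $p=1$.

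### New results

A discrete group is *ICC* if it is nontrivial and all its nontrivial conjugacy classes are infinite.

**Theorem A.** *Let $G$ be an ICC group, let $H$ be any discrete group, and let $p,q\in[1,\infty)$ be not both $2$. Let $\Phi:X_q(H)\to X_p(G)$ be an isomorphism of complex algebras, not assumed continuous. Then $G\cong H$ and $\delta(p)=\delta(q)$.*

*More precisely, $\Phi$ is bounded, and there are an isomorphism $\theta:H\to G$, a character $\chi:H\to\mathbb T$ and an invertible $w\in CV_p(G)$ such that*
$$\Phi(\lambda(h))=\chi(h)\,w\,\lambda(\theta(h))\,w^{-1}\qquad(h\in H).$$
*If $X=PF$ or $X=PM$, then $w^{\pm1}\in PM_p(G)$.*

For example, when $p\ne2$ the algebras $PM_p(\mathbb F_n)$, $n\ge2$, are pairwise non-isomorphic as abstract algebras. So are the algebras $PM_p(G)$ of non-isomorphic countable amenable ICC groups. For $p=2$ the latter are all isomorphic by Connes' theorem, and an isomorphism of the former was recently announced in [O].

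For a discrete group $G$, let $R(G)$ be its FC-hypercentre. It is obtained by transfinitely factoring out the elements with finite conjugacy class. It is amenable, and it is the smallest normal subgroup whose quotient is ICC or trivial.

**Theorem B.** *Let $G,H$ be arbitrary discrete groups and let $p,q\in[1,\infty)\setminus\{2\}$. If $PF_p(G)\cong PF_q(H)$ as complex algebras, then $G/R(G)\cong H/R(H)$.*

**Theorem C.** *There is an absolute constant $c>0$ with the following property. Let $G,H$ be locally compact groups and let $p,q\in[1,\infty)$ be not both $2$. Suppose that an algebra isomorphism $\Phi:X_q(H)\to X_p(G)$ satisfies*
$$\|\Phi\|\,\|\Phi^{-1}\|\le \exp\big(c\max\{\delta(p),\delta(q)\}\big).$$
*Then $G\cong H$ as topological groups. If the groups are infinite, then also $\delta(p)=\delta(q)$.*

### Sharpness and scope

The ICC hypothesis cannot be dropped from Theorem A. For an ICC group $\Gamma$, the non-isomorphic groups $\Gamma\times\mathbb Z_4$ and $\Gamma\times\mathbb Z_2^2$ both have algebra $X_p(\Gamma)^{\oplus4}$.

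The bound in Theorem C is optimal up to the value of $c$. On $\mathbb C^4$, the $\ell^p$ and $\ell^2$ operator norms differ by a factor of at most $4^{\delta(p)}$. Hence a \*-isomorphism $C^*(\mathbb Z_4)\cong C^*(\mathbb Z_2^2)$ has distortion at most $256^{\delta(p)}$ in the $p$-norms. For finite groups the exponent cannot be recovered in Theorem C, because the norms depend continuously on $p$.

As in [GT], we do not decide when conjugate exponents give isomorphic algebras. For $L^1$-algebras, the one-sided hypothesis of [KW] is weaker than that of Theorem C.

### Method

When $p\neq2$, every element of a bounded group of convolvers has a uniformly large coefficient. After unitarizing the group by an unbounded operator, this becomes the *positive height* condition of Ioana, Popa and Vaes [IPV, Theorem 3.1]. We cannot apply their theorem directly, because $\Phi$ is not known to preserve traces. Its extension by Krogager and Vaes [KV, Theorem 4.1] requires both weak mixing and a non-intertwining condition, and in each of our cases only one of these is available. Section 3 therefore proves a new height theorem by a different method.

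## 2. Preliminaries on discrete groups

In Sections 2–4, $G$ is discrete and we write $g$ for $\lambda(g)$. Let $M$ be the group von Neumann algebra, $\tau$ its trace, and $\widetilde M$ the algebra of affiliated operators. Write $L^1,L^2$ for the noncommutative $L^1$- and $L^2$-spaces, with norms $\|\cdot\|_1,\|\cdot\|_2$. Then
$$M\subset L^2=\ell^2(G)\subset L^1\subset\widetilde M.$$

An element $x\in L^1$ is determined by its coefficients $x(g)=\tau(xg^{-1})$. We write $|x|_s$ for the $\ell^s$-norm of these coefficients, so that $|x|_2=\|x\|_2$ and $|x|_\infty\le\|x\|_1$. The product $L^2\times L^2\to L^1$ is convolution of coefficients.

We use the following standard facts of noncommutative integration; see [N, FK].

* With the measure topology, $\widetilde M$ is a complete topological \*-algebra in which $M$ is dense. If $x_n\to0$ in measure and $(y_n),(z_n)$ are bounded in $L^2$, then $y_nx_nz_n\to0$ in measure.
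* If $N\subset M$ is a von Neumann subalgebra, then $\widetilde N$ is closed in $\widetilde M$ and $\widetilde N\cap M=N$.
* Call $S\subset L^1$ *uniformly integrable* if for each $\varepsilon>0$ there is $R$ with $S\subset R\,\mathrm{Ball}(M)+\varepsilon\,\mathrm{Ball}(L^1)$. Bounded subsets of $L^2$ are examples. Such a set is relatively weakly compact, and a net in it that converges in measure converges in $L^1$.

An operator $a\in CV_p(G)$ is left convolution by a function. The columns of its matrix lie in $\ell^p$ and the rows lie in $\ell^{p'}$. Hence
$$\|a\|_2\le|a|_r\le\|a\|,\qquad r=\min(p,p'),\tag{1}$$
where $\|a\|$ is the operator norm on $\ell^p(G)$. In particular, $CV_p(G)$ is a subalgebra of $\widetilde M$ contained in $L^2$. We shall use the following consequence.

**(Cl)** *If $A=PM_p(G)$ or $CV_p(G)$, and a bounded net in $A$ converges in measure, then its limit lies in $A$.*

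Indeed, by (1) the net converges in $L^1$, hence coefficientwise, hence weak\*.

**Lemma 2.1.** *Every algebra isomorphism $\Phi$ from a Banach algebra $B$ onto $X_p(G)$ is bounded.*

*Proof.* The Fuglede–Kadison determinant $\Delta$ is multiplicative on an algebra of affiliated operators containing $L^2$ [HS, §2]. By Jensen's inequality, $\Delta(x)\le\|x\|_2$.

For $a\in X_p(G)$, (1) gives $\|e^{a/n}\|_2=1+\operatorname{Re}\tau(a)/n+O(n^{-2})$. Since $\Delta(e^a)=\Delta(e^{a/n})^n$, we get $\Delta(e^a)\le e^{\operatorname{Re}\tau(a)}$. Therefore, for $z\in\mathbb C$,
$$1=\Delta(e^{za})\Delta(e^{-za})\le\|e^{za}\|\,e^{-\operatorname{Re}(z\tau(a))}.$$
If $\rho$ exceeds the spectral radius of $a$, then $\|e^{za}\|=O(e^{\rho|z|})$. It follows that $|\tau(a)|$ is at most the spectral radius of $a$.

Since $\Phi$ preserves spectra, $|\Phi(b)(g)|\le\|b\,\Phi^{-1}(g^{-1})\|$ for all $b\in B$ and $g\in G$. Now apply the closed graph theorem. ∎

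A set $S\subset L^1$ has *positive height* if $\inf_{x\in S}|x|_\infty>0$.

**Lemma 2.2.** *Let $\mathcal V$ be a set of unitaries in $M$ and let $x,y\in L^2$. If $x\mathcal Vy$ has positive height, then so does $\mathcal V$.*

*Proof.* Approximate $x,y$ by $x_0,y_0\in\mathbb CG$ and use
$$|xvy|_\infty\le|x_0|_1|y_0|_1|v|_\infty+\|x-x_0\|_2\|y\|_2+\|x_0\|_2\|y-y_0\|_2.\qquad∎$$

## 3. Unitary groups of positive height

**Theorem 3.1.** *Let $G$ be ICC, and let $\mathcal V$ be a group of unitaries in $M$ with positive height. Assume one of the following.*

*(a) $\mathcal V''=M$.*

*(b) Every finite-dimensional subspace of $L^2$ invariant under conjugation by $\mathcal V$ lies in $\mathbb C1$.*

*Then $\xi^*\mathcal V\xi\subset\mathbb TG$ for some unitary $\xi\in M$.*

*Proof.* Consider a net $(v_i)$ in $\mathcal V$, to be specified in Step 2, and a cofinal ultrafilter on its index set. Limits and the phrase "almost all $i$" refer to this ultrafilter.

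For a family $\mathbf g=(g_i)$ in $G$, define a contraction on $L^2$ by
$$T_{\mathbf g}\xi=\text{weak-}\lim v_i\xi g_i^{-1}.$$
Its matrix in the basis $G$ is
$$\langle T_{\mathbf g}t,s\rangle=\lim v_i(sg_it^{-1}).\tag{2}$$

Call $\mathbf g$ *free* if, for each $(s,t)\ne(e,e)$, we have $sg_i\ne g_it$ for almost all $i$. Equivalently, the map $(s,t)\mapsto sg_it^{-1}$ is injective on any given finite set for almost all $i$. If $\mathbf g$ is not free, there are $s,t\ne e$ with
$$g_itg_i^{-1}=s\quad\text{for almost all }i.\tag{3}$$

**Step 1. For any net $(v_i)$, the number $\kappa=\sup_{\mathbf g}\|T_{\mathbf g}\|$ equals $1$.**

For a nonempty finite set $F\subset L^2$, put
$$\alpha(F)=\inf_{v\in\mathcal V}\max_{\xi\in F}|v\xi|_\infty .$$
Let $\alpha$ be the supremum of $\alpha(F)$ over such subsets of the unit ball. Positive height gives $0<\alpha\le1$. Fix $F$ in the unit ball and $\varepsilon>0$.

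Call $\mathbf g,\mathbf k$ equivalent if there is $s\in G$ with $g_i=sk_i$ for almost all $i$. In that case $T_{\mathbf k}\xi=(T_{\mathbf g}\xi)s$. Since $(T_{\mathbf g}\xi)(s)=\lim(v_i\xi)(sg_i)$, pairwise inequivalent families $\mathbf g^1,\dots,\mathbf g^n$ satisfy
$$\sum_j\|T_{\mathbf g^j}\xi\|_2^2\le\|\xi\|_2^2 .$$
Hence, up to right translation by $G$, only finitely many vectors $T_{\mathbf g}\xi$ with $\xi\in F$ have norm greater than $\varepsilon$. Let $F'$ consist of $0$ and representatives of these vectors. Its elements have norm at most $\kappa$, so $\alpha(F')\le\kappa\alpha$.

Fix $v\in\mathcal V$. Since $vv_i\in\mathcal V$ and $F$ is finite, there are $\xi\in F$ and $\mathbf g$ such that $|\tau(vv_i\xi g_i^{-1})|\ge\alpha(F)$ for almost all $i$. Thus
$$\alpha(F)\le|\tau(vT_{\mathbf g}\xi)|\le\max\Big\{\varepsilon,\ \max_{\eta\in F'}|v\eta|_\infty\Big\}.$$
Taking the infimum over $v$ gives $\alpha(F)\le\max\{\varepsilon,\kappa\alpha\}$. Therefore $\alpha\le\kappa\alpha$, and $\kappa=1$.

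**Step 2. The net can be chosen so that $\|T_{\mathbf g}\|\le799/800$ whenever $\mathbf g$ is not free.**

*Case (a).* We use the averaging argument from Popa's intertwining theorem [P, §2]. Let $x_1C_1,\dots,x_nC_n$ be cosets of subgroups of infinite index, and let $P_j$ be the projection onto $\ell^2(x_jC_j)$. We claim that
$$m:=\inf_{v\in\mathcal V}\sum_j\|P_jv\|_2^2=0.$$

The commutant $\mathcal N_j$ of the right translations by $C_j$ contains $M$ and $P_j$. It has the faithful normal semifinite trace $\operatorname{Tr}_j(Y)=\sum_{xC_j\in G/C_j}\langle Yx,x\rangle$, and $\operatorname{Tr}_j(P_j)=1$.

Consider the weak\* closed convex hull of $\{(v^*P_jv)_j:v\in\mathcal V\}$. On it, the function $\sum_j\operatorname{Tr}_j(Y_j^*Y_j)$ is finite, lower semicontinuous and strictly convex. Its unique minimizer $(Y_j)$ commutes with $\mathcal V$, hence with $M$. So each positive operator $Y_j$ has constant diagonal. Since $\operatorname{Tr}_j(Y_j)\le1$ and $[G:C_j]=\infty$, this constant is zero. But $\sum_j\langle Y_j1,1\rangle\ge m$, which proves the claim.

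We can therefore choose $(v_i)$ whose $\ell^2$-norm on every coset of every infinite-index subgroup tends to zero. If (3) holds, then for fixed $a,b\in G$ almost all $ag_ib^{-1}$ lie in a single coset of the centralizer of $btb^{-1}$. This centralizer has infinite index, so $T_{\mathbf g}=0$ by (2).

*Case (b).* A unitary representation without nonzero finite-dimensional subrepresentations has a net of group elements tending weakly to zero. Apply this to conjugation on $L^2\ominus\mathbb C1$. By density, the resulting net satisfies
$$v_ixv_i^*\to\tau(x)1\quad\text{weakly in }L^1,\qquad x\in L^1.$$

Put $\varepsilon=1/20$. Suppose that (3) holds and $\|T_{\mathbf g}\|>1-\varepsilon^2/2=799/800$. Then there are unit vectors $\xi,\eta$ with $\lim\|v_i\xi-\eta g_i\|_2\le\varepsilon$. Consequently,
$$\lim\|v_i\xi\xi^*v_i^*-\eta\eta^*\|_1\le2\varepsilon,\qquad
\lim\|v_i\xi t\xi^*v_i^*-\eta s\eta^*\|_1\le2\varepsilon .$$
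Put $z=\tau(\xi t\xi^*)$. Passing to weak limits gives
$$\|1-\eta\eta^*\|_1\le2\varepsilon,\qquad\|z1-\eta s\eta^*\|_1\le2\varepsilon.$$

Write $\eta=(\eta\eta^*)^{1/2}u$ with $u\in M$ unitary. Then $\|\eta-u\|_2^2\le\|\eta\eta^*-1\|_1\le2\varepsilon$. Since $s\neq e$,
$$1\le\|z1-s\|_1=\|z1-usu^*\|_1\le2\varepsilon+2\sqrt{2\varepsilon}<1,$$
a contradiction.

**Step 3. There are a free family $\mathbf g$, a unitary $\xi$ and a unit vector $\eta$ with $\|v_i\xi-\eta g_i\|_2\to0$.**

If $\mathbf g$ is free, then (2) and $\|v_i\|_2=1$ give the Hilbert–Schmidt bound $\|T_{\mathbf g}\|_{HS}\le1$. Let $\mathbf k$ be another free family. If $k_i=sg_it$ for some $s,t$ and almost all $i$, then $\|T_{\mathbf k}\|=\|T_{\mathbf g}\|$. Otherwise the two matrices in (2) sample disjoint coefficients of $v_i$, and
$$\|T_{\mathbf g}\|_{HS}^2+\|T_{\mathbf k}\|_{HS}^2\le1.$$
By Step 2, all the operators $T_{\mathbf g}$ of norm greater than $799/800$ therefore have the same norm. By Step 1, that norm is $1$.

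Choose a free $\mathbf g$ with $\|T_{\mathbf g}\|=1$. Its Hilbert–Schmidt norm is at most $1$, so $T_{\mathbf g}=\langle\,\cdot\,,\xi\rangle\eta$ for unit vectors $\xi,\eta$. The unit vectors $v_i\xi g_i^{-1}$ converge weakly to $\eta$, hence in norm.

For $t\ne e$, freeness implies that $g_itg_i^{-1}$ leaves every finite set. Hence
$$T_{\mathbf g}(\xi t)=\text{weak-}\lim\eta\,g_itg_i^{-1}=0.$$
So $\tau(\xi^*\xi t)=0$ for all $t\ne e$. This says that $\xi^*\xi=1$, so $\xi$ is a unitary in $M$.

**Step 4. Conclusion.**

By Lemma 2.2, the group $\mathcal W=\xi^*\mathcal V\xi$ satisfies $\beta:=\inf_{w\in\mathcal W}|w|_\infty>0$. Put $w_i=\xi^*v_i\xi$ and $\zeta=\xi^*\eta$. Then $\|w_i-\zeta g_i\|_2\to0$.

For $x,y\in L^2$ we have
$$\lim|xg_iy|_\infty=|x|_\infty|y|_\infty .$$
This follows from freeness when $x,y\in\mathbb CG$, and by approximation in general. Thus, for $w,w'\in\mathcal W$,
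$$\beta\le\lim|ww_iw'|_\infty=|w\zeta|_\infty|w'|_\infty .$$
Taking the infimum over $w'$ gives $|w\zeta|_\infty\ge1$. Since $\|w\zeta\|_2=1$, we get $w\zeta\in\mathbb TG$. This also holds for $w=1$, so $\mathcal W\subset\mathbb TG$. ∎

## 4. Bounded groups of convolvers

Bounded groups in a finite von Neumann algebra are unitarizable [VZ]. We adapt this fixed-point idea to convolvers, which are not assumed to be bounded on $\ell^2(G)$.

**Lemma 4.1.** *Let $p\ne2$, and let $\mathcal G$ be a bounded subgroup of the invertible group of $CV_p(G)$. There is a positive invertible $d\in\widetilde M$ with $d^{\pm1}\in L^2$ such that $d\mathcal Gd^{-1}$ is a group of unitaries of positive height.*

*Proof.* Let $K=\sup_{u\in\mathcal G}\|u\|$ and $r=\min(p,p')<2$. Let $\mathcal C$ be the closed convex hull of $\{u^*u:u\in\mathcal G\}$ in $L^1$.

Given $t>0$, split $u=u_0+u_1$, where $u_0$ retains the coefficients of modulus greater than $t$. By (1),
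$$\|u_0\|_M\le|u_0|_1\le t^{1-r}K^r,\qquad\|u_1\|_2^2\le t^{2-r}K^r.$$
Also $\|u^*u-u_0^*u_0\|_1\le2K\|u_1\|_2$. So $\mathcal C$ is uniformly integrable and weakly compact.

For $u\in\mathcal G$, the map $b\mapsto u^*bu$ is continuous in measure and preserves the convex hull above. By uniform integrability, it maps $\mathcal C$ norm-continuously into itself. Being affine, it is also weakly continuous on $\mathcal C$.

The action is distal in norm. Indeed, if $\|u_n^*(b-b')u_n\|_1\to0$, then $b=b'$, because $(u_n^{-1})$ is bounded in $L^2$. The Ryll-Nardzewski theorem [NA] says that a norm-distal group of weakly continuous affine maps of a weakly compact convex set has a fixed point. So there is $b\in\mathcal C$ with $u^*bu=b$ for all $u\in\mathcal G$.

For $x\in M$ we have $|\tau(x)|=|\tau(u^{-1}ux)|\le K\|ux\|_2$. Squaring and taking limits of convex combinations gives $|\tau(x)|^2\le K^2\tau(x^*bx)$. With $x=(b+\varepsilon)^{-1}$, this yields $\tau((b+\varepsilon)^{-1})\le K^2$. Hence $d=b^{1/2}$ is invertible and $d^{\pm1}\in L^2$. The identity $u^*bu=b$ says that $dud^{-1}$ is unitary.

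Finally,
$$K^{-2}\le\|u\|_2^2\le|u|_\infty^{2-r}K^r .$$
So $\mathcal G$ has positive height. By Lemma 2.2, so does $d\mathcal Gd^{-1}$. ∎

**Theorem 4.2.** *Let $G$ be ICC, let $p\ne2$, and let $A=PM_p(G)$ or $CV_p(G)$. Let $\mathcal G\subset A^\times$ be a bounded subgroup satisfying one of the following.*

*(a) The span of $\mathcal G$ is dense in $\ell^2(G)$.*

*(b) Every finite-dimensional subspace of $A$ invariant under conjugation by $\mathcal G$ lies in $\mathbb C1$.*

*Then there are $w\in A^\times$ and homomorphisms $\chi:\mathcal G\to\mathbb T$ and $\theta:\mathcal G\to G$ such that*
$$u=\chi(u)\,w\,\theta(u)\,w^{-1}\qquad(u\in\mathcal G).$$
*In case (a), $\theta$ is surjective.*

*Proof.* Let $\mathcal V=d\mathcal Gd^{-1}$ be as in Lemma 4.1. We verify the corresponding hypothesis of Theorem 3.1.

In case (a), the span of $\mathcal V$ is dense in $\widetilde M$, because conjugation by $d$ is a homeomorphism of $\widetilde M$. For $N=\mathcal V''$ we obtain $\widetilde N=\widetilde M$, so $N=M$.

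In case (b), let $E\subset L^2$ be finite-dimensional and invariant under conjugation by $\mathcal V$. The formula
$$(v\cdot Y)(x)=vY(v^*xv)v^*$$
defines a unitary action on $\operatorname{Hom}(E,L^2)$ with the Hilbert–Schmidt norm. It also defines an isometric action on $\operatorname{Hom}(E,L^1)$ with the operator norm.

By the mean ergodic theorem, some net $(Q_j)$ of convex combinations of these maps converges strongly on the first space to the projection onto the fixed vectors. By density, $(Q_j)$ converges strongly on the second space to a contraction $Q$ whose range consists of fixed vectors.

Suppose that $Y(E)\subset d\,\mathbb CG\,d^{-1}$. For $v=dud^{-1}$ and $x\in E$,
$$d^{-1}(v\cdot Y)(x)\,d=u\big(d^{-1}Y(v^*xv)\,d\big)u^{-1}.$$
The right side is bounded in $A$, uniformly in $u$. By (Cl), the space $d^{-1}(QY)(E)\,d$ lies in $A$. It is finite-dimensional and invariant under conjugation by $\mathcal G$. Hence $QY$ takes scalar values.

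The space $d\,\mathbb CG\,d^{-1}$ is dense in $L^1$: if $y\in M$ annihilates it, then all coefficients of $d^{-1}yd\in L^1$ vanish, so $y=0$. Therefore $QY$ takes scalar values for every $Y$. The inclusion $E\to L^1$ is fixed by $Q$, so $E\subset\mathbb C1$.

In both cases Theorem 3.1 now gives a unitary $\xi$. Put $w=d^{-1}\xi$. Then $w^{\pm1}\in L^2$ and $w^{-1}uw=\chi(u)\theta(u)$ for homomorphisms $\chi,\theta$. In case (a), $\mathcal V''=M$ forces $\theta(\mathcal G)=G$.

It remains to show that $w^{\pm1}\in A$. In both cases, the only vectors of $L^2$ fixed under conjugation by $\theta(\mathcal G)$ are scalars. So for every $y\in L^2$, the element $\tau(y)1$ lies in the $L^2$-closed convex hull of $\{lyl^{-1}:l\in\theta(\mathcal G)\}$. For $g\in G$ and $l=\theta(u)$ we have
$$w\,l(w^{-1}g)l^{-1}=\overline{\chi(u)}\,ugl^{-1},\qquad
l(gw)l^{-1}\,w^{-1}=\chi(u)\,lgu^{-1}.$$
The right sides are uniformly bounded in $A$. Taking convex combinations and using (Cl), we find that $\tau(w^{-1}g)\,w$ and $\tau(gw)\,w^{-1}$ lie in $A$. Each of these scalar factors is nonzero for some $g$. ∎

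## 5. Recovering the exponent

The next lemma uses Rudin–Shapiro measures, as Cowling and Fournier [CF] did to distinguish spaces of convolvers on a fixed group. We add random signs so that the argument tolerates perturbations.

**Lemma 5.1.** *Let $G,H$ be locally compact groups with $H$ infinite. Let $\Psi$ be a bounded linear map from $\operatorname{span}\lambda(H)\subset CV_q(H)$ to $CV_p(G)$. Suppose that there are an injective map $\theta:H\to G$ and scalars $z_h\in\mathbb T$ with*
$$\|\Psi(\lambda(h))-z_h\lambda(\theta(h))\|\le\tfrac12\qquad(h\in H).$$
*Then $\delta(p)\le\delta(q)$.*

*Proof.* Start with $S_0=\{e\}$ and $P_0=Q_0=1$. Choose $h_n\notin S_{n-1}S_{n-1}^{-1}$, and put $S_n=S_{n-1}\sqcup h_nS_{n-1}$. For independent uniform signs $\varepsilon_n$, define
$$P_n=P_{n-1}+\varepsilon_n\lambda(h_n)Q_{n-1},\qquad Q_n=P_{n-1}-\varepsilon_n\lambda(h_n)Q_{n-1}.$$
Then $P_n=\sum_{h\in S_n}W_h\lambda(h)$, where the $W_h$ are, up to sign, the $N=2^n$ distinct Walsh functions of $\varepsilon_1,\dots,\varepsilon_n$.

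By the parallelogram law, $P_n$ has norm at most $\sqrt{2N}$ on $L^2(H)$. Its norms on $L^1(H)$ and $L^\infty(H)$ are at most $N$. By Riesz–Thorin, its norm on $L^q(H)$ is at most $\sqrt2\,N^{1/2+\delta(q)}$.

Suppose that $p\le2$. Choose a unit vector $f\in L^p(G)$ supported in a set $V$ whose translates $\theta(h)V$, $h\in S_n$, are disjoint. The restriction of $\Psi(\lambda(h))f$ to $\theta(h)V$ has norm at least $1/2$. Moreover $\Psi(\lambda(h))f=\mathbb E[W_h\Psi(P_n)f]$, so $|\Psi(\lambda(h))f|\le\mathbb E|\Psi(P_n)f|$ pointwise. Therefore
$$\tfrac12N^{1/p}\le\big\|\,\mathbb E|\Psi(P_n)f|\,\big\|_{L^p(G)}\le\sqrt2\,\|\Psi\|\,N^{1/2+\delta(q)}.$$
Letting $n\to\infty$ proves the claim. For $p>2$, apply the same argument to the adjoints on $L^{p'}(G)$. ∎

## 6. Proofs of Theorems A and B

### Proof of Theorem A

Put $A=X_p(G)$ and $B=X_q(H)$. By Lemma 2.1, $\Phi$ and $\Phi^{-1}$ are bounded.

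A central element of $A$ is a square-summable class function, hence a scalar. The sum of a finite conjugacy class of $H$ is central in $B$. It follows that $H$ is also ICC.

Neither exponent equals $2$. Otherwise we may assume by symmetry that $q=2\ne p$, so that $B$ is a unital $C^*$-algebra. The image of its unitary group is bounded and spans $A$. By Theorem 4.2(a), this image is conjugate into $\mathbb TG$. For self-adjoint $b\in B$, the norm-continuous path $t\mapsto\Phi(e^{itb})$ must then consist of scalars. This gives $B=\mathbb C$, a contradiction.

Now let $\mathcal G=\Phi(H)$. If $X=PF$, then $\mathcal G\subset PM_p(G)^\times$ satisfies hypothesis (a) of Theorem 4.2.

If $X=PM$ or $CV$, then $\mathcal G$ satisfies hypothesis (b). To see this, pull a finite-dimensional invariant subspace back to $B\subset\ell^2(H)$, and choose an orthonormal basis $x_1,\dots,x_n$ of it. The function $h\mapsto\sum_j|x_j(h)|^2$ is a summable class function, so it is supported at $e$.

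In all cases we obtain
$$\Phi(h)=\chi(h)\,w\,\theta(h)\,w^{-1},$$
with $w$ as in the statement. The homomorphism $\theta$ is injective because $\Phi$ is injective. If $X=PF$, it is surjective by Theorem 4.2.

If $X=PM$ or $CV$, apply the same argument to $\Phi^{-1}$, obtaining an implementing element $w'\in B^\times$. Composing the two formulas shows that $z=\Phi(w')w\in A^\times$ satisfies $z^{-1}Gz\subset\mathbb T\theta(H)$. If some $k\in G$ were not in $\theta(H)$, then
$$\tau(g\,zk^{-1}z^{-1})=\tau(z^{-1}gz\,k^{-1})=0\qquad(g\in G).$$
The invertible element $zk^{-1}z^{-1}$ would be zero. Hence $\theta$ is surjective.

Lemma 5.1, applied to $w^{-1}\Phi(\cdot)w$, gives $\delta(p)\le\delta(q)$. The reverse inequality follows by symmetry. ∎

### Proof of Theorem B

If $N\lhd G$ is amenable, the quotient map induces a contractive homomorphism $PF_p(G)\to PF_p(G/N)$ with dense range. We recall the standard argument. Choose a section $\sigma:G/N\to G$. For a Følner set $F\subset N$, define an isometry $J_F:\ell^p(G/N)\to\ell^p(G)$ by
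$$(J_Ff)(\sigma(x)n)=|F|^{-1/p}f(x)1_F(n).$$
Along a Følner net, $\|\lambda(g)J_Ff-J_F\lambda(gN)f\|\to0$ for all $g$ and $f$. This gives the norm inequality.

Let $Q_G,Q_H$ be these homomorphisms for $R(G),R(H)$, and let $\Phi:PF_q(H)\to PF_p(G)$ be an isomorphism. It is bounded by Lemma 2.1. Theorem 4.2(a) gives
$$Q_G\Phi(h)=\chi(h)\,w\,\theta(h)\,w^{-1},$$
where $\theta:H\to G/R(G)$ is surjective. This formula also holds, trivially, when $G/R(G)$ is trivial. Multiplication by a character is an isometric automorphism of $PF_q(H)$ preserving $\ker Q_H$, so we may assume $\chi=1$.

Put $K=\ker\theta$. Then $K\supset R(H)$, and the bounded functional $\tau Q_G\Phi$ restricts to $1_K$ on $H$.

We claim that $1_{K/R(H)}$ defines a bounded functional on $PF_q(H/R(H))$. This is clear for $q=1$. Let $q>1$, and let $\mu$ be a finitely supported probability measure on $K$. Since $\tau Q_G\Phi(\mu^n)=1$ for all $n$, the norm of $\mu$ on $\ell^q(H)$ is $1$. By interpolation, its norm on $\ell^2(H)$ is also $1$. Kesten's criterion shows that $K$ is amenable. The claim follows by composing $PF_q(H/R(H))\to PF_q(H/K)$ with the trace.

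By density, $\tau Q_G\Phi$ therefore factors through $Q_H$. Since $\ker Q_H$ is an ideal and $\Phi$ is surjective, all coefficients of $Q_G\Phi(b)$ vanish for $b\in\ker Q_H$. Thus $\Phi(\ker Q_H)\subset\ker Q_G$, and by symmetry equality holds.

For $k\in K$ we have $Q_G\Phi(k-1)=0$, hence $Q_H(k-1)=0$. So $K=R(H)$, and $\theta$ induces the required isomorphism. ∎

## 7. Locally compact groups

In this section, norms of functions are ordinary $L^p(G)$-norms, and bounded functions act by multiplication. Testing on a function of small support shows that
$$\|z\lambda(g)-z'\lambda(g')\|\ge1\qquad(g\ne g',\ z,z'\in\mathbb T).\tag{4}$$

We use one result of Gardella and Thiel [GT, Lemma 4.8 of the 2018 arXiv version]: *an automorphism of the Haar measure algebra of $G$ that commutes with all right translations is a left translation.*

Alspach [A] showed that almost isometries of $L^p$-spaces are close to isometries. We need an equivariant version with linear dependence on $\delta(p)$, which we prove by quantifying Lamperti's disjointness argument.

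**Proposition 7.1.** *There is an absolute constant $c_0\in(0,1]$ with the following property. If $p\ne2$ and $a\in CV_p(G)$ is invertible with $\|a^{\pm1}\|\le e^{c_0\delta(p)}$, then*
$$\|a-z\lambda(g)\|\le\tfrac1{10}$$
*for some $z\in\mathbb T$ and some $g\in G$. By (4), $g$ is unique.*

*Proof.* Take $c_0\le1/6$, and put $K=e^{c_0\delta(p)}\le2$ and $\gamma=\sqrt{6c_0}$. We prove the estimate with $O(\gamma)$ in place of $1/10$, for small $\gamma$. All implied constants are absolute. Note that $K=1+O(\gamma)$.

If $p=1$, then $a$ is a measure and $1=\sum_ga(\{g\})\,a^{-1}(\{g^{-1}\})$. So $a$ has an atom of modulus at least $1/K$, and the rest of $a$ has norm at most $K-1/K$. This settles $p=1$. By taking adjoints, we may now assume $1<p<2$.

*Step 1: approximate preservation of disjointness.* For $x,y\in\mathbb C$,
$$\tfrac12\big(|x+y|^p+|x-y|^p\big)\le(|x|^2+|y|^2)^{p/2}\le|x|^p+|y|^p-(2-2^{p/2})\min(|x|,|y|)^p .$$
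The first inequality is concavity. The second holds because $t^p+1-(t^2+1)^{p/2}$ is increasing for $t\ge1$.

Let $T=a^{\pm1}$, and let $\xi,\zeta$ have disjoint supports. Integrating with $x=T\xi$ and $y=T\zeta$ gives
$$(2-2^{p/2})\,\big\||T\xi|\wedge|T\zeta|\big\|^p\le(K^p-K^{-p})(\|\xi\|^p+\|\zeta\|^p).$$
Here $2-2^{p/2}\ge1-p/2=p\delta(p)$ and $K^p-K^{-p}\le3c_0p\delta(p)$. Hence $\||T\xi|\wedge|T\zeta|\|\le\gamma\max(\|\xi\|,\|\zeta\|)$.

For arbitrary $\xi,\zeta$, apply this to $\xi1_{\{|\xi|>|\zeta|\}}$ and $\zeta1_{\{|\xi|\le|\zeta|\}}$. We obtain
$$\big\||T\xi|\wedge|T\zeta|\big\|\le\gamma\max(\|\xi\|,\|\zeta\|)+4\big\||\xi|\wedge|\zeta|\big\|.\tag{5}$$

*Step 2: averaging.* Suppose that an operator $S$ satisfies $\|[S,1_F]\|\le\beta$ for every measurable set $F$. Then $\|S-f\|\le2\beta$ for some $f\in L^\infty(G)$.

Indeed, the measurable sign functions $s$ form an abelian group, and $\|sSs-S\|\le2\beta$. By the Markov–Kakutani theorem, the weak operator closed convex hull of the operators $sSs$ contains a fixed point. This fixed point commutes with every $1_F$, so it is a multiplication operator.

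*Step 3: finding the translation.* Fix a measurable set $E$ and put $P=a1_Ea^{-1}$. Let $\xi$ be a unit vector supported in a set $F$, and put $\zeta=1_{F^c}P\xi$. Then $\|\zeta\|\le4$, and $\xi,\zeta$ are disjoint. By (5) for $a^{-1}$,
$$\big\||1_Ea^{-1}\xi|\wedge|a^{-1}\zeta|\big\|=O(\gamma).$$
By (5) for $a$,
$$\|\zeta\|=\big\||P\xi|\wedge|\zeta|\big\|=O(\gamma).$$
Thus $\|1_{F^c}P1_F\|=O(\gamma)$ for all $F$, and so $\|[P,1_F]\|=O(\gamma)$.

By Step 2, $\|P-f\|=O(\gamma)$ for some function $f$. Since $P^2=P$, we have $\|f^2-f\|_\infty=O(\gamma)$. Rounding $f$ to an indicator function gives a set $\varphi(E)$ with
$$\|a1_Ea^{-1}-1_{\varphi(E)}\|=O(\gamma).$$

Distinct indicator functions are at distance $1$. For small $\gamma$, it follows that $\varphi$ is well defined on the measure algebra, preserves complements and intersections, and commutes with right translations. The same construction for $a^{-1}$ gives its inverse. By the lemma quoted above, there is $g\in G$ with $\varphi(E)=gE$ for all $E$.

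*Step 4: finding the scalar.* The operator $b=\lambda(g)^{-1}a$ satisfies $\|[b,1_E]\|=O(\gamma)$ for all $E$. By Step 2, $\|b-f\|=O(\gamma)$ for some $f\in L^\infty(G)$. Since $b$ commutes with right translations,
$$\sup_{s\in G}\|f-f(\,\cdot\,s)\|_\infty=O(\gamma).$$
For sets $E,F$ of finite positive measure, $\int|E\cap Fs^{-1}|\,ds=|E||F|>0$. Hence the essential range of $f$ has diameter $O(\gamma)$. So $\|b-z1\|=O(\gamma)$ for some $z\in\mathbb C$. Since $\|b^{\pm1}\|\le K$, we have $|z|=1+O(\gamma)$, and we may take $|z|=1$. ∎

### Proof of Theorem C

Put $c=c_0^2/16$ and $D=\|\Phi\|\|\Phi^{-1}\|$. By symmetry, assume $\delta(p)\ge\delta(q)$. If either group is trivial, both algebras are one-dimensional and both groups are trivial. So assume they are nontrivial.

If $X=PM$ or $CV$, put $A=X_p(G)$ and $B=X_q(H)$. If $X=PF$, let $A$ and $B$ be the left multiplier algebras. In that case $A$ is isometrically identified with
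$$\{a\in CV_p(G):a\,PF_p(G)\subset PF_p(G)\}.$$
(A multiplier $S$ corresponds to a weak\* cluster point of $S(e_i)$, where $(e_i)$ is a contractive approximate identity.) The same holds for $B$, and $\Phi$ extends by $S\mapsto\Phi S\Phi^{-1}$.

In all cases we have an isomorphism $\Phi:B\to A$ of unital algebras containing the left translations, with $\|\Phi^{\pm1}\|\le D\le2$.

**Step 1. We have $\delta(q)>c_0\delta(p)/16$.**

Suppose not. Take $h\ne e$ in $H$, and put $x=\lambda(h)+\lambda(h^{-1})$. The operator $e^{itx}$ is unitary on $L^2(H)$ and has norm at most $e^{2|t|}$ on $L^1(H)$ and $L^\infty(H)$. By Riesz–Thorin, for $|t|\le2$,
$$\|\Phi(e^{itx})\|\le De^{8\delta(q)}\le e^{c_0\delta(p)}.$$
By Proposition 7.1, $\Phi(e^{itx})$ is within $1/10$ of $\mathbb T\lambda(g_t)$ for some $g_t$. By (4) and norm continuity, $g_t=e$ for all such $t$. So the spectrum of $e^{itx}$ in $B$ has diameter at most $1/5$.

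On the other hand, $\lambda(h)$ has the approximate eigenvalue $1$, and an approximate eigenvalue $z\in\mathbb T$ with $\operatorname{Re}z\le0$. To see this, use the vectors $\sum_{k=0}^{n-1}z^{-k}1_{h^kV}$, with $V$ so small that the translates are disjoint. If $h$ has finite order, take $n$ to be that order and $z^n=1$. Otherwise let $n\to\infty$.

Thus the spectrum of $e^{itx}$ contains $e^{2it}$ and $e^{2it\operatorname{Re}z}$. These points are antipodal for $t=\pi/(2-2\operatorname{Re}z)\le2$, a contradiction.

**Step 2. The group isomorphism.**

By Step 1, $D\le e^{c_0\delta(q)}\le e^{c_0\delta(p)}$. Proposition 7.1 gives maps $\theta:H\to G$ and $\theta':G\to H$ with
$$\operatorname{dist}\big(\Phi(\lambda(h)),\mathbb T\lambda(\theta(h))\big)\le\tfrac1{10},\qquad
\operatorname{dist}\big(\Phi^{-1}(\lambda(g)),\mathbb T\lambda(\theta'(g))\big)\le\tfrac1{10}.\tag{6}$$
Multiplying two instances of the first estimate shows that $\Phi(\lambda(hk))$ is within $3/10$ of $\mathbb T\lambda(\theta(h)\theta(k))$. By (4), $\theta$ is a homomorphism.

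Similarly, $\lambda(h)$ is within $3/10$ of $\mathbb T\lambda(\theta'\theta(h))$, so $\theta'\theta=\mathrm{id}$. In the same way, $\theta\theta'=\mathrm{id}$.

**Step 3. Continuity.**

Let $h_i\to e$ in $H$. For $b\in PF_q(H)$ we have $\lambda(h_i)b\to b$ in norm, and hence $\Phi(\lambda(h_i))\Phi(b)\to\Phi(b)$.

If $X=PF$, it follows that $\Phi(\lambda(h_i))\to1$ strongly, because $PF_p(G)$ acts nondegenerately. In the other cases we argue as in [GT, §5]. Any weak\* cluster point $y\in A$ of $\Phi(\lambda(h_i))$ satisfies $\Phi^{-1}(y)b=b$ for all $b\in PF_q(H)$. Hence $y=1$, and $\Phi(\lambda(h_i))\to1$ weak\*.

In either case, for every compact neighbourhood $V$ of $e$ in $G$,
$$|V|^{-1}\big\langle\Phi(\lambda(h_i))1_V,1_V\big\rangle\to1.$$
By (6), eventually $\theta(h_i)V\cap V\ne\emptyset$, that is, $\theta(h_i)\in VV^{-1}$. So $\theta$ is continuous, and the same argument applies to $\theta'$.

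Finally, if the groups are infinite, (6) and Lemma 5.1, applied to $\Phi$ and $\Phi^{-1}$, give $\delta(p)=\delta(q)$. ∎
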